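\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,url}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{\mathbb A}
\newcommand{\CP}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title[Retract versus stable rationality]{Retract versus stable rationality over $\overline{\Q}$ and in positive characteristic}
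\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraically closed field which is not algebraic over a finite field.
We show that there is a retract rational $k$-variety which is not stably rational.
In characteristic zero, the variety is defined and retract rational over $\Q$.
This extends a recent result of Gong--Liang--Xu, who found a complex example that depends on a transcendental parameter.
The proof rests on a factorization theorem for birational maps which holds in positive and in mixed characteristic.
\end{abstract}

\maketitle

\section{Introduction}

A variety $X$ is retract rational if its identity factors rationally through a projective space \cite{saltman}.
Every stably rational variety has this property.
The converse fails over non-closed fields: the norm one torus of a separable extension of prime degree $\ell\geq 5$ with Galois group $S_\ell$ is retract rational but not stably rational, see \cite[Theorem 4.1]{endo}.
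Schreieder \cite{Sch} used these tori to prove that norm varieties are geometrically retract rational. He drew attention to the question whether the two notions differ over algebraically closed fields, see also \cite[\S 1]{Sch-ICM}.

Gong, Liang and Xu \cite{GLX} have recently shown that they differ over $\C$.
Their example is the geometric generic fibre of a family of torus bundles over rational surfaces, and the obstruction is the motivic volume of Nicaise--Shinder \cite{NS}, cf.\ \cite{KT}.
The motivic volume and the theorem of Larsen--Lunts \cite{LL}, which is needed to evaluate it, are used in residue characteristic zero, where resolution of singularities and weak factorization are available.
The argument therefore does not apply in positive characteristic.
Nor does it give an example over $\overline \Q$, all of whose nontrivial valuations have positive residue characteristic.
In this paper we settle the question for all algebraically closed fields other than the fields $\overline \F_p$.

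\begin{theorem}\label{thm:main}
Let $k$ be an algebraically closed field which is not algebraic over a finite field, and let $\ell\geq 5$ be a prime which is invertible in $k$.
Then there is a $k$-variety of dimension $\ell+1$ which is retract rational but not stably rational.
If $k$ has characteristic zero, it can be chosen to be the base change of a smooth projective variety which is retract rational over $\Q$.
\end{theorem}

Such varieties can be written down.

\begin{theorem}\label{thm:explicit}
For a prime number $p$, let $N$ be the norm of the algebra
$$
\Q(x,y)[\theta]/(\theta^5+\theta^2+1-u^{-1}),\ \ \text{where}\ \ u=x+\frac{p}{(x^2+1)y^2-x^2-2}.
$$
The sixfold $N(z_0+z_1\theta+\dots+z_4\theta^4)=1$, with coordinates $x,y,z_0,\dots,z_4$, is retract rational over $\Q$.
For all but finitely many $p$, it is not stably rational over $\C$.
\end{theorem}

We follow \cite{GLX} in degenerating a torus bundle so that a norm one torus over a non-rational curve appears. The lattice invariant in Section \ref{sec:tori} is also adapted from there.
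The main task is to do without weak factorization.
We replace smooth models by finite quotients of de Jong's towers of semistable curves \cite{dJ}.
Such a tower depends on an ordered transcendence basis and, as in the integration theory of Hrushovski--Kazhdan \cite{HK}, one has to understand what happens when two variables are interchanged.
We do not look for a model which suits both orders.
Instead, we interleave the models for the two orders.
The resulting morphisms have fibres which are homologically trivial and of dimension at most two, and in these dimensions homology determines the class in a suitable Grothendieck group (Lemma \ref{lem:surface}).

\subsection{Notation}\label{subsec:notation}
Schemes are quasi-projective over a field or a discrete valuation ring. A variety is an integral scheme over a field.
A morphism is \emph{radicial} if it is a finite universal homeomorphism.
A \emph{semistable curve} over an integral scheme is a flat projective family of geometrically connected, at worst nodal curves with smooth generic fibre.
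Its total space is integral, and it is normal if the base is.

A \emph{function field} over a field $K$ is the \emph{perfect closure} of a finitely generated extension of $K$.
We write $\kappa(x)$ for the perfect closure of the residue field of a point $x$, and $\kappa(X)$ for this field at the generic point of an integral scheme $X$.
A \emph{conic extension} of a function field $E$ is a field $\kappa(Q)$, where $Q$ is a smooth conic over $E$.
Two function fields over $K$ are \emph{equivalent} if they are joined by a zigzag of $K$-isomorphisms and conic extensions.
We denote the class of $E$ by $\langle E\rangle$ and put $\langle X\rangle:=\langle\kappa(X)\rangle$.

A conic extension $E'/E$ is a union of fields of rational functions of smooth conics over $E$. Hence
\begin{equation}\label{eq:points}
Z(E')=Z(E)
\end{equation}
if $Z$ is an abelian variety or a smooth projective curve of positive genus.
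Suppose that $K$ is perfect. If the function subfields of $E$ of transcendence degree one and positive genus have a largest member, we call it the \emph{base} of $E$ and denote it by $b(E)$.
By (\ref{eq:points}), a conic extension affects neither the existence nor the value of the base.

\section{A lemma on surfaces}

A proper surjective morphism is \emph{tree-like} if its geometric fibres are connected, have dimension at most one, and have first $\lambda$-adic Betti number zero, where $\lambda$ is a prime different from the characteristic.
Radicial morphisms are tree-like.
The property is stable under base change, and it spreads out from the generic fibre.
If $V'\to V$ is tree-like and equivariant for a finite group $N$, then $V'/N\to V/N$ is tree-like.
Indeed, up to radicial maps, its geometric fibres are finite quotients of those of $V'\to V$.

Let $\Phi$ be tree-like over a perfect field $L$.
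Consider the graph whose vertices are the points of $\Phi_{\bar L}$ and whose edges are the closed points on the normalizations of its one-dimensional components.
An edge joins its image in $\Phi_{\bar L}$ to the generic point of its component.
The components are rational and the graph is a tree.
The Galois group acts with finite orbits and without inversions, so it fixes a vertex.
Every other vertex has the same stabilizer as the edge which leads from it towards the fixed one.
Passing to orbits, we obtain the following.
\begin{itemize}
\item[$(*)$] There are a point $o\in\Phi$, with $L$ algebraically closed in $\kappa(o)$, and a bijection $x\mapsto e(x)$ from $\Phi\setminus\{o\}$ to the set of orbits of edges. The edge $e(x)$ joins $x$ to a vertex closer to $o$, and $\kappa(e(x))$ is the algebraic closure of $L$ in $\kappa(x)$.
\end{itemize}

For a perfect field $\kappa$, let $\cK_d(\kappa)$ be the group generated by the classes of $\kappa$-schemes of dimension at most $d$, modulo the scissor relations and the relations $[V']=[V]$ for tree-like morphisms $V'\to V$.
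Without the bound on the dimension we get a ring $\cK(\kappa)$.

\begin{lemma}\label{lem:fubini}
Let $V_1\to V$ and $V_2\to V$ be morphisms of $\kappa$-schemes.
If for all $y\in V$ their fibres have the same class in $\cK(\kappa(y))$, then $[V_1]=[V_2]$ in $\cK(\kappa)$.
If the fibres have the same class in $\cK_{d-\dim y}(\kappa(y))$, where $\dim y:=\dim\overline{\{y\}}$, then $[V_1]=[V_2]$ in $\cK_d(\kappa)$.
\end{lemma}
\begin{proof}
The finitely many relations used at a generic point of $V$ spread out over a radicial cover of an open neighbourhood. We conclude by noetherian induction.
\end{proof}

\begin{lemma}\label{lem:surface}
Let $\Phi_4\to\Phi_3\to\Phi_2$ be morphisms of projective schemes of dimension at most two over a perfect field $\kappa$.
Assume that $\Phi_3\to\Phi_2$ is surjective with geometrically connected fibres, and that $\Phi_4\to\Phi_2$ and $\Phi_3\to\Spec\kappa$ are compositions of tree-like morphisms.
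Then $[\Phi_2]=1$ in $\cK_d(\kappa)$, where $d=\dim\Phi_2$.
\end{lemma}
\begin{proof}
Call a $\kappa$-scheme \emph{ruled} if it has dimension at most two and if $\kappa(x)$ is a conic extension of some function field for each two-dimensional point $x$.
A scheme of dimension at most two which is tree-like over a ruled scheme is ruled.
Hence $\Phi_3$ is ruled.
Over a two-dimensional point of $\Phi_2$, the fibre of $\Phi_3$ is finite and geometrically connected.
So $\Phi_2$ is ruled, and then so are all schemes in the two compositions.

Up to radicial maps, a ruled surface shares a dense open subset with a smooth conic bundle over a curve.
A smooth projective curve of genus zero is tree-like over its field of constants.
Using only relations among ruled schemes of dimension at most $d$, we can therefore write
\begin{equation}\label{eq:normal-form}
[\Phi_2]=\sum_C m_C[C]+\sum_L n_L[\Spec L].
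\end{equation}
Here the $C$ are smooth projective curves of positive genus with pairwise non-isomorphic fields $\kappa(C)$, and the $L$ are finite extensions of $\kappa$.

We determine the coefficients with two (co)homology theories on ruled schemes.
Both are functorial for proper morphisms, have localization sequences, send tree-like morphisms to isomorphisms, and are finite dimensional on points and smooth projective curves.
By the above d\'evissage they are finite dimensional on all ruled schemes, and their Euler characteristics may be applied to (\ref{eq:normal-form}).

\smallskip
\emph{Step 1. We have $m_C=0$ for all $C$.}
Fix $M=\kappa(C)$.
For a ruled scheme $V$, we define a complex $\partial:A_1(V)\to A_0(V)$ of $\Q$-vector spaces.
A basis of $A_0(V)$ is given by the points $x$ with $b(\kappa(x))\simeq M$ over $\kappa$.
A basis of $A_1(V)$ is given by the pairs $(x,v)$, where $x$ is a two-dimensional point and $v$ is a divisorial valuation of $\kappa(x)/\kappa$, up to equivalence, with residue field $\kappa(v)\simeq M$.
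We put
$$
\partial(x,v)=\epsilon\,[x]-\epsilon'\,[c(v)].
$$
Here $\epsilon=1$ if $\kappa(x)$ has a base on which $v$ is trivial and which maps onto $\kappa(v)$.
Likewise, $\epsilon'=1$ if $v$ has a centre $c(v)$ on $V$ and $\kappa(c(v))=\kappa(v)$.
In all other cases the coefficients are zero.
A closed subscheme $W\subset V$ gives a subcomplex with quotient $A_\bullet(V\setminus W)$.

Let $f:V'\to V$ be proper.
We put $f_*[x]=[f(x)]$ if $\kappa(f(x))\subset\kappa(x)$ have the same base.
We put $f_*(x,v)=(f(x),v|_{\kappa(f(x))})$ if $f(x)$ is two-dimensional and the restriction of $v$ has the same residue field as $v$.
All other basis elements go to zero.
A composition of field embeddings is bijective if and only if each of them is.
This shows that $f_*$ is functorial, and that $f_*\partial(x,v)=\partial f_*(x,v)$ if $\dim f(x)=2$.
If $\dim f(x)=1$ and $v$ is trivial on $\kappa(f(x))$, then $c(v)$ exists and lies over $f(x)$, so the two terms of $f_*\partial(x,v)$ cancel.
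In the remaining cases both terms vanish.
Hence $f_*$ is a map of complexes.

Let $f$ be tree-like.
To see that $f_*$ is a quasi-isomorphism, we filter by $\dim f(x)$ and treat each point $y\in V$ separately.
If $\dim y=2$, the two graded pieces are isomorphic. If $\dim y=0$, both vanish.
Let $\dim y=1$, and let $x$ be a two-dimensional point over $y$.
A divisorial valuation of $\kappa(x)$ which is nontrivial on $\kappa(y)$ corresponds to a fibre component on a smooth surface fibred in conics, so its residue field has genus zero.
The pairs $(x,v)$ that occur are therefore edges of the tree $V'_y$.
In the notation of $(*)$, a point $z\neq o$ of $V'_y$ is a basis element if and only if $e(z)$ is. In that case $\partial e(z)=\pm[z]$ modulo a vertex closer to $o$.
So the graded piece is quasi-isomorphic to its part at $o$, which maps isomorphically to the part of $A_\bullet(V)$ at $y$.

Now the quasi-isomorphism $A_\bullet(\Phi_4)\to A_\bullet(\Phi_2)$ factors through $A_\bullet(\Phi_3)$, which is acyclic because $A_\bullet(\Spec\kappa)=0$.
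Hence $A_\bullet(\Phi_2)$ is acyclic.
Its Euler characteristic is $m_C$ by (\ref{eq:normal-form}).

\smallskip
\emph{Step 2. We have $\sum n_L[\Spec L]=1$.}
Let $\kappa'/\kappa$ be a finite Galois extension which splits all $L$, and let $H\subset\Gal(\kappa'/\kappa)$ be a subgroup.
Let $|V|^H$ be the fixed locus of $H$ on the Berkovich space of $V_{\kappa'}$, taken for the trivial absolute value.
We use the theory $H^*_c(|V|^H,\Q)$.

The Berkovich space of a tree-like curve over a complete non-archimedean field is a compact tree: it is uniquely arcwise connected and is the inverse limit of its finite subtrees, cf.\ \cite[\S\S4.1--4.3]{Ber}.
The same holds for a connected smooth projective curve over a trivially valued field.
A finite group of homeomorphisms of such a space preserves a cofinal family of finite subtrees.
Its fixed locus is thus an inverse limit of non-empty finite trees, and so it has the cohomology of a point.
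This gives finite dimensionality for curves.
It also shows that for a tree-like morphism $V'\to V$, the proper map $|V'|^H\to|V|^H$ has acyclic fibres. By proper base change, this map induces an isomorphism on $H^*_c$.

It follows that $|\Phi_3|^H$ has the cohomology of a point. In particular, $|\Phi_2|^H$ is non-empty.
The cohomology of $|\Phi_2|^H$ injects into that of $|\Phi_3|^H$, because it maps isomorphically to that of $|\Phi_4|^H$.
Taking Euler characteristics in (\ref{eq:normal-form}) and using Step 1, we find
$$
\sum_L n_L\cdot\#\Hom_\kappa(L,\kappa')^H=1
$$
for all $H$.
A virtual finite $\Gal(\kappa'/\kappa)$-set is determined by the numbers of fixed points of all subgroups. This proves Step 2, and hence the lemma.
\end{proof}

\section{Factorization}\label{sec:factorization}

From now on, $\F$ is an algebraically closed field.
Let $S$ be either $\Spec\F$ or the spectrum of a complete discrete valuation ring $R$ with residue field $\F$.
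Let $K$ be the field of rational functions of $S$.

A \emph{model} of a function field $E/K$ is a normal integral projective $S$-scheme $Y$, dominant over $S$, with an identification $\kappa(Y)=E$.
A model of an extension of $E$ \emph{dominates} $Y$ if the inclusion of fields is induced by a morphism.
A morphism between two models of $E$ is radicial over a dense open subset, and it has geometrically connected fibres by Stein factorization.
If $G$ is a finite group of $K$-automorphisms of $E$, a \emph{$G$-model} is a model to which the action extends.
Any finite set of models is dominated by a $G$-model.

We use equivariant semistable reduction for curves in the following form.

\begin{theorem}[{de Jong \cite[Theorem 2.4]{dJ}; see also \cite{Temkin}}]\label{thm:dJ}
Let $F\subset E$ be a $G$-stable function field which is algebraically closed in $E$, with $E/F$ of transcendence degree one. Let $Y$ be a $G$-model of $E$.
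Then there are a finite Galois extension $E'/E^G$ containing $E$ and a $\Gal(E'/E^G)$-equivariant semistable curve $C\to B$, where $C$ is a model of $E'$ which dominates $Y$, and $B$ is a model of the algebraic closure of $F$ in $E'$.
\end{theorem}

Let $\mathbf t=(t_1,\dots,t_n)$ be a transcendence basis of $E^G/K$.
For a finite extension $E'/E$, let $E'_i$ be the algebraic closure of $K(t_1,\dots,t_i)$ in $E'$.
A \emph{$\mathbf t$-tower} consists of a finite Galois extension $E'/E^G$ containing $E$ and a $\Gal(E'/E^G)$-equivariant sequence of semistable curves
$$
C_n\longrightarrow C_{n-1}\longrightarrow\dots\longrightarrow C_0,
$$
where $C_i$ is a model of $E'_i$.
We call the $G$-model $C_n/\Gal(E'/E)$ of $E$ \emph{$\mathbf t$-nodal}, or simply \emph{nodal}.
All finite extensions are taken in a fixed algebraic closure of $E$.

\begin{lemma}\label{lem:towers}
Suppose that for each $i$ we are given finitely many models of finite extensions of $E_i$.
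Then there is a $\mathbf t$-tower $C_\bullet$ such that $C_i$ dominates them for each $i$.
\end{lemma}
\begin{proof}
After enlarging $E$ to a Galois extension of $E^G$, we may assume that we are given a single equivariant model $Y_i$ of each $E_i$.
The case $n=0$ is then clear.
Otherwise, Theorem \ref{thm:dJ} gives a semistable curve $C\to B$ with $C$ dominating $Y_n$.
By induction, there is a tower $D_\bullet$ for $\kappa(B)$, with its group action, which dominates $B$ and the $Y_i$ for $i<n$.
We put $C\times_BD_{n-1}$ on top of it.
\end{proof}

\begin{lemma}\label{lem:curve}
Let $C\to D$ be a dominant morphism of semistable curves over a model $B$.
Let $H$ be a finite group of automorphisms of $C$ over $D$ with $\kappa(C)^H=\kappa(D)$.
Then $C/H\to D$ is tree-like.
\end{lemma}
\begin{proof}
The fibres are geometrically connected and have dimension at most one.
Let $b\in B$. Choose a complete discrete valuation ring $A$ with algebraically closed residue field, and a dominant map $\Spec A\to B$ which sends the closed point to $b$.
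The normal surface $\Sigma=C_A/H$ is radicial over $(C/H)_A$, so we may consider the fibres of $\Sigma\to D_A$ instead.

We resolve the singularities of $D_A$, which are of type $A_m$, and then blow up closed points. By flattening, we reach a regular surface $\tilde D$ whose normalization $\tilde\Sigma$ in the field of rational functions of $\Sigma$ dominates $\Sigma$.
The map $\tilde\Sigma\to\tilde D$ is radicial, and the fibres of $\tilde D\to D_A$ are points or trees of projective lines.
Since $\tilde\Sigma\to\Sigma$ has geometrically connected fibres, the first cohomology of a fibre of $\Sigma\to D_A$ injects into that of its preimage in $\tilde\Sigma$, which is zero.
\end{proof}

A \emph{chain} is a composition of tree-like morphisms between $G$-models of $E$.

\begin{lemma}\label{lem:chain}
If a $\mathbf t$-tower $C'_\bullet$ dominates a $\mathbf t$-tower $C_\bullet$ termwise, then the induced morphism of nodal $G$-models is a chain.
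\end{lemma}
\begin{proof}
Let $E'\subset E''$ be the fields of the two towers and let $N=\Gal(E''/E)$.
The morphism factors through the $G$-models
$$
Z_i:=(C_n\times_{C_i}C'_i)/N,\qquad i=n,\dots,0,-1,
$$
where $C_{-1}=C'_{-1}=S$.
Fix $i\geq0$, and let $H\subset N$ be the normal subgroup which acts trivially on $C_n$ and on $C'_{i-1}$.
Put $D=C_i\times_{C_{i-1}}C'_{i-1}$.
The extension $E'/E'_i$ is regular, so $\kappa(D)$ is algebraically closed in $E'\cdot\kappa(D)=(E'')^H$.
Hence $\kappa(C'_i)^H=\kappa(D)$.
The map $C'_i/H\to D$ is therefore radicial if $i=0$, and tree-like by Lemma \ref{lem:curve} if $i>0$.
We obtain $Z_i\to Z_{i-1}$ from it by base change along the flat map $C_n\to C_i$, followed by the quotient by $N/H$.
So $Z_i\to Z_{i-1}$ is tree-like.
\end{proof}

We call a morphism $Y_2\to Y_1$ of $G$-models of $E$ \emph{elementary} if it extends to a sequence of $G$-models
$$
Y_4\longrightarrow Y_3\longrightarrow Y_2\longrightarrow Y_1
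$$
such that $Y_4\to Y_2$ and $Y_3\to Y_1$ are chains, and the fibres of $Y_4\to Y_1$ have dimension at most two.
Tree-like morphisms of $G$-models are elementary.
By Lemma \ref{lem:surface}, the fibre $\Phi$ of an elementary morphism over any point $y$ satisfies
\begin{equation}\label{eq:elementary}
[\Phi]=1\ \ \text{in}\ \ \cK_{\dim\Phi}(\kappa(y)).
\end{equation}

\begin{proposition}\label{prop:factorization}
Let $Y_0$ be a $G$-model of $E$.
Any two nodal $G$-models which dominate $Y_0$, possibly for different transcendence bases, are joined by a zigzag of elementary morphisms between $G$-models which dominate $Y_0$.
\end{proposition}
\begin{proof}
For a fixed basis, this follows from Lemmas \ref{lem:towers} and \ref{lem:chain}.
By the exchange lemma, any two ordered transcendence bases are related by steps $\mathbf t\leadsto\mathbf t'$ of three kinds: replacing the last element, permuting the first $n-1$ elements, and interchanging the last two.
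For each step it suffices to join one $\mathbf t$-nodal model over $Y_0$ to one $\mathbf t'$-nodal model.
The first kind does not change the notion of tower, which also settles the case $n\leq1$.
We argue by induction on $n$.

For a step of the second kind, let $C_\bullet$ be a $\mathbf t$-tower with field $E'$ which dominates $Y_0$.
Then $B=C_{n-1}$ is an equivariant nodal model of $E'_{n-1}$.
By induction, it is joined by an equivariant zigzag over $B$ to a $(t'_1,\dots,t'_{n-1})$-nodal model.
We apply the operation $B'\mapsto(C_n\times_BB')/\Gal(E'/E)$ to this zigzag.
The operation preserves tree-like morphisms and does not increase the dimension of fibres, so it preserves elementary morphisms.
The new zigzag ends in a $\mathbf t'$-nodal model, as one sees by pulling $C_n$ back to a tower for the end of the old one.

For a step of the third kind, we use Lemma \ref{lem:towers} to choose successively a $\mathbf t$-tower $C^1_\bullet$ dominating $Y_0$, a $\mathbf t'$-tower $C^2_\bullet$, a $\mathbf t$-tower $C^3_\bullet$ and a $\mathbf t'$-tower $C^4_\bullet$.
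We require that $C^{j+1}_i$ dominates $C^j_i$ for $i\neq n-1$, and that $C^{j+2}_i$ dominates $C^j_i$ for all $i$.
Let $B=C^4_{n-2}$.
We replace the two top terms of each tower by their base change to $B$, and the other terms by those of $C^4_\bullet$.
The new towers dominate each other in the same way, and so they give nodal models $Y_4\to Y_3\to Y_2\to Y_1$.
By Lemma \ref{lem:chain}, $Y_4\to Y_2$ and $Y_3\to Y_1$ are chains.
All four models lie over the same finite quotient of $B$, with fibres of dimension two.
Hence $Y_2\to Y_1$ is elementary, as we want.
\end{proof}

\section{Volumes and stable birational types}

In this section the group $G$ is trivial.
Let $U$ be a normal integral scheme, dominant over $S$.
Choose a model $\bar U$ which contains $U$ as an open subset, and a nodal model $Y\to\bar U$.
For $y\in U$ we put
$$
\tau_U(y):=[Y_y]\in\cK(\kappa(y)).
$$
By Proposition \ref{prop:factorization}, (\ref{eq:elementary}) and Lemma \ref{lem:fubini}, this does not depend on $Y$.
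It does not depend on $\bar U$ either, because two choices are dominated by a common nodal model.

\begin{lemma}\label{lem:tau}
Let $f:U'\to U$ be either a smooth morphism with $U'$ integral, or the projection $U\times_S\cQ\to U$ for a semistable curve $\cQ\to S$.
Then $\tau_{U'}(y)$ is the base change of $\tau_U(f(y))$ for all $y\in U'$.
In particular, $\tau_U=1$ if $U$ is smooth over $S$.
\end{lemma}
\begin{proof}
If $Y$ is nodal, then so is $Y\times_S\cQ$. This settles the second case.
Taking $\cQ=\CP^1_S$, we reduce the first case to that of an \'etale morphism.
Choose a tower for $\kappa(U)$, with field $E'$, whose top term $C_n$ dominates $\bar U$ and $\bar U'$.
The quotients $Y$ and $Y'$ of $C_n$ by $\Gal(E'/\kappa(U))$ and $\Gal(E'/\kappa(U'))$ are nodal models, and $Y'\to Y$ is finite.
The map $Y'_{U'}\to U'\times_UY_U$ is proper, quasi-finite and generically radicial, and its target is normal.
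It is therefore radicial, which gives the claim.
\end{proof}

If $S=\Spec R$, we define the \emph{volume} of a function field $E/K$ by
$$
\vol(E):=[Y_\F]\in\cK(\F),
$$
where $Y$ is any nodal model of $E$.
Two nodal models are dominated by a third, so this is well defined for the same reason as $\tau$.
Since $S$ and $Y\times_S\CP^1_S$ are nodal,
\begin{equation}\label{eq:vol}
\vol(\kappa(X))=1\ \ \text{if $X$ is stably rational over $K$.}
\end{equation}

The next result replaces the theorem of Larsen--Lunts.
Let $\Z[\mathcal E]$ be the free abelian group on the equivalence classes of function fields over $\F$, see Section \ref{subsec:notation}.

\begin{proposition}\label{prop:measure}
There is a group homomorphism $\mu:\cK(\F)\to\Z[\mathcal E]$ with $\mu(Y)=\langle Y\rangle$ for every nodal model $Y$ over $S=\Spec\F$.
The same formula holds for every smooth projective variety.
\end{proposition}
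\begin{proof}
We construct $\mu$ on $\cK_d(\F)$ by induction on $d$, the case $d=0$ being clear.
Let $V$ be a variety of dimension $d$.
Choose a nodal model $Y$ of $\kappa(V)$ which maps to a compactification of $V$, and a dense open subset $U\subset V$ over which $Y$ is radicial.
We put
$$
\mu(V):=\langle V\rangle-\mu(Y\setminus Y_U)+\mu(V\setminus U).
$$
This is unchanged if we shrink $U$.
By (\ref{eq:elementary}) and Lemma \ref{lem:fubini}, a proper closed subset of a model has the same class in $\cK_{d-1}(\F)$ as its preimage under an elementary morphism.
So Proposition \ref{prop:factorization} shows that $\mu(V)$ does not depend on $Y$.
The definition is compatible with the removal of proper closed subsets and with radicial maps. In particular, it extends additively to all schemes of dimension at most $d$.

It remains to show that $\mu(V')=\mu(V)$ if $V'\to V$ is tree-like and $\dim V'=d$.
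By induction and the radicial case, we may assume that $V$ is a variety of dimension $d-1$. We may also shrink $V$ and replace it by a radicial cover.
We normalize the components of $V'$ and cancel vertices against edges by $(*)$, applied to a finite subtree which contains $o$ and all generic points.
This reduces us to a smooth conic bundle $V'\to V$ over a smooth variety.

Choose a transcendence basis of $E=\kappa(V')$ whose first $d-1$ elements lie in $\kappa(V)$.
Take a tower $C_\bullet$, with field $E'$, such that $C_d$ and $C_{d-1}$ dominate compactifications of $V'$ and $V$.
We can arrange that the conic is split over $E'_{d-1}$, and that a splitting induces a morphism $C_d\to\CP^1\times C_{d-1}$.
Let $N=\Gal(E'/E)$ and $H=\Gal(E'/E\cdot E'_{d-1})$.
By Lemma \ref{lem:curve}, $C_d/H\to\CP^1\times C_{d-1}$ is tree-like.
The fibres of $C_d/H\to C_{d-1}$ are curves, so this map is tree-like by the Leray spectral sequence.
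Hence so is $Y':=C_d/N\to Y:=C_{d-1}/N$.

Both $Y'$ and $Y$ are nodal, and so $\mu(Y')=\langle V'\rangle=\langle V\rangle=\mu(Y)$.
By induction, it follows that $\mu(Y'_U)=\mu(U)$ for every dense open subset $U\subset Y$.
After shrinking $V$, the preimages of $V$ in $Y$ and $Y'$ are radicial over $V$ and $V'$, respectively.
Thus $\mu(V')=\mu(V)$, which completes the construction.
The last assertion follows from Lemmas \ref{lem:tau} and \ref{lem:fubini}.
\end{proof}

\section{Norm one tori}\label{sec:tori}

The following lemma is a variant of \cite[Proposition 2.2 and Lemma 4.1]{GLX}.
As smooth compactifications are not available, we use lattices of units, as in \cite{CTS}.

\begin{lemma}\label{lem:torus}
Let $\ell\geq5$ be a prime which is invertible in $\F$, and let $Y$ be a smooth projective curve of positive genus over $\F$.
Let $T$ be the norm one torus of a separable extension of $\F(Y)$ of degree $\ell$ with Galois group $S_\ell$.
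Then $\kappa(T)$, regarded as a function field over $\F$, has base $\kappa(Y)$. It is not equivalent to $\kappa(Y\times V)$ for any $\F$-variety $V$.
\end{lemma}
\begin{proof}
Let $F=\kappa(Y)$, and let $F'=\kappa(Y')$ be the $S_\ell$-extension which splits $T$, with $Y'$ a smooth projective curve.
As $T$ is geometrically rational, (\ref{eq:points}) gives $Z(\kappa(T))=Z(F)$ for all abelian varieties and curves of positive genus $Z$ over $\F$.
In particular, $b(\kappa(T))=F$.

Suppose that $\kappa(T)$ is equivalent to $\kappa(Y\times V)$.
The zigzag identifies the bases of all its members, and the base of $\kappa(Y\times V)$ must be the field of the first factor.
So $\kappa(T)$ and $\kappa(V_F)$ are equivalent as function fields over $F$.
We construct an invariant which rules this out.

Let $C=\F_\ell$, regarded as the group of translations in $\F_\ell\rtimes\F_\ell^*\subset S_\ell$.
Let $\chi$ be the tautological character of $\F_\ell^*$.
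For a finite $\F_\ell[\F_\ell^*]$-module $A$, let $\varepsilon(A)$ be the multiplicity of $\chi$ minus that of $\chi^{-1}$.
For a $\Z_{(\ell)}[S_\ell]$-lattice $M$, put
$$
\delta(M):=\varepsilon(\hat H^0(C,M))-\varepsilon(\hat H^1(C,M)).
$$
Let $P$ be a permutation lattice or a lattice of rank one.
Then $\hat H^{\pm1}(C,P)=0$, and $\hat H^0(C,P)$ is self-dual, so $\delta(P)=0$.
The long exact sequence of Tate cohomology shows that
\begin{equation}\label{eq:delta}
\delta(M')=\delta(M)\ \ \text{for any exact sequence}\ \ 0\to M\to M'\to P\to0.
\end{equation}

For a smooth geometrically integral $F$-variety $U$, put
$$
\Lambda(U):=(\mathcal O(U_{F'})^*/F'^*)\otimes\Z_{(\ell)}\ \ \text{and}\ \ \Pi(U):=\Pic(U_{F'})\otimes\Z_{(\ell)}.
$$
Radicial covers change neither module, because $\ell$ is invertible in $\F$.
Hence finite generation of $\Pi(U)$ depends only on $\kappa(U)$.
If it holds, we may shrink $U$ so that $\Pi(U)=0$, and we set $\delta(\kappa(U)):=\delta(\Lambda(U))$.
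Further shrinking extends $\Lambda(U)$ by a permutation lattice, so this is well defined by (\ref{eq:delta}).

Let $Q\to U$ be a smooth conic bundle.
Then $\Pi(Q)\simeq\Pi(U)\oplus\Z_{(\ell)}$, so $\delta$ is defined for $\kappa(Q)$ if and only if it is defined for $\kappa(U)$.
Assume that $\Pi(U)=0$, and let $D\subset Q$ be the closure of a point of degree at most two on the generic fibre.
Then $\Pi(Q\setminus D)=0$, and $\Lambda(Q\setminus D)/\Lambda(U)$ is a lattice of rank at most one.
By (\ref{eq:delta}), $\delta$ is thus invariant under equivalence over $F$.

We have $\Pi(T_F)=0$ and $\Lambda(T_F)=\Z_{(\ell)}^{\oplus\ell}/\Z_{(\ell)}$.
For this lattice $\hat H^0$ vanishes, while $\hat H^1=H^2(C,\Z)=\Hom(C,\Q/\Z)$ has character $\chi^{-1}$.
Since $\ell\geq5$, we have $\chi\neq\chi^{-1}$, and so $\delta(\kappa(T))=1$.

On the other hand, let $U\subset V$ be a smooth dense open subset and let $J$ be the Jacobian of $Y'$.
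By (\ref{eq:points}), $J(\kappa(V_F))=J(F)$, so every morphism $U\to J$ is constant.
By the seesaw principle, every line bundle on $U\times Y'$ is an exterior product.
Hence $\Pi(U_F)$ is generated by divisors defined over $\F$. It is finitely generated, because $\kappa(V_F)$ is equivalent to $\kappa(T)$.
We may therefore shrink $U$ over $\F$ so that $\Pi(U_F)=0$.
By Rosenlicht's lemma, $\Lambda(U_F)$ is generated by units of $U$, so $S_\ell$ acts trivially on it.
Thus $\delta(\kappa(V_F))=0$, a contradiction.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:explicit}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $k$ has characteristic $p>0$, let $\F=\overline\F_p$, $K_0=\F(t)$ and $R=\F[[t]]$.
If $k$ has characteristic zero, choose a prime $p>\ell$ and let $\F=\overline\F_p$, $K_0=\Q$, $R=W(\F)$ and $t=p$.
In both cases $K_0$ embeds into $k$ and into the fraction field $K$ of $R$.
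The polynomials below have coefficients in $\F$ in the first case and in $\Z$ in the second. All conditions on them refer to their images over $\F$.

\smallskip
\emph{Step 1. A torus over the line.}
Let $\varphi=\theta^2\psi(\theta)+c$, where $\psi$ is monic and separable of degree $\ell-2$ with $\psi(0)\neq0$, and where the constant $c$ makes $\varphi$ separable.
The last condition excludes at most $\ell-1$ values of $c$.
The function $u=1/\varphi(\theta)$ defines a finite cover $\CP^1_R\to\CP^1_R$ of degree $\ell$.
Its Galois group over $\F(u)$ is transitive of prime degree, and the inertia group at $u=1/c$ is generated by a transposition. So this Galois group is $S_\ell$.

Let $\cU\subset\CP^1_R$ be the largest open subset over which the cover is \'etale.
We call the finitely many points of $\CP^1_\F\setminus\cU_\F$ \emph{bad}. The point $\infty$ is not bad.

The torus $\{z_1\cdots z_\ell=1\}$ has a smooth projective $S_\ell$-equivariant toric compactification \cite{CHS}.
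Twisting it by our cover, we get a smooth projective family $\mathcal P\to\cU$ which compactifies the norm one torus of the cover.
Let $\cW\to\CP^1_R$ be a model which restricts to $\mathcal P$ over $\cU$.

Choose a tower $C_\bullet$, with field $E'$, which dominates $\cW$.
Then $C_0=\Spec R_1$ for a finite extension $R_1/R$ of discrete valuation rings.
Let $N=\Gal(E'/\kappa(\mathcal P_{R_1}))$.
For every finite extension $R'/R_1$ of discrete valuation rings, $C_\bullet\times_{R_1}R'$ is a tower over $R'$, and $(C_n/N)\times_{R_1}R'$ is a nodal model of $\kappa(\mathcal P_{R'})$.
Its special fibre
$$
\Omega\longrightarrow\CP^1_\F
$$
does not depend on $R'$.

Over $\F$, we also fix a model $\bar P\to\CP^1_\F$ which restricts to $\mathcal P_\F$ over $\cU_\F$, and a nodal model $\Omega'\to\bar P$.
Put
$$
\beta:=\sum_{u\ \mathrm{bad}}([\Omega_u]-[\Omega'_u])\in\cK(\F).
$$
By induction on the dimension, the classes of nodal models over $\F$ generate $\cK(\F)$.
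So $1$, $[\Omega]$ and $\beta$ are integral combinations of the classes of finitely many nodal models $V_1,\dots,V_r$.

\smallskip
\emph{Step 2. The variety $X$.}
Fix $e\geq2$ prime to $p$.
Let $A(x)$ and $B(x)$ be monic polynomials of the same degree $a\geq2$, such that $AB$ is separable and does not vanish at any bad point.
The polynomial
$$
f=A(x)y^e-B(x)
$$
defines a smooth curve $Y\subset\CP^1_\F\times\CP^1_\F$ of genus $(a-1)(e-1)$.
The map $x:Y\to\CP^1_\F$ has degree $e$. Over the bad points it is \'etale and $y$ is finite.
We take $a$ so large that no $\kappa(V_j)$ has a base of genus $(a-1)(e-1)$.

Let $X$ be a $K_0$-variety which is birational to the total space of the norm one torus of
$$
K_0(x,y)[\theta]/(\varphi(\theta)-u^{-1}),\ \ \text{where}\ \ u=x+t/f(x,y).
$$
It has dimension $\ell+1$. In characteristic zero we choose it smooth and projective.
The torus is retract rational over $K_0(x,y)$ by \cite[Theorem 4.1]{endo}.
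A variety which is fibred over a retract rational base with retract rational generic fibre is retract rational \cite[Lemma 2.5]{Sch}.
Hence $X$ is retract rational over $K_0$.

Suppose that $X_k$ is stably rational.
By specialization, $X$ is then stably rational over $\overline{K}_0$, and so over a finite extension of $K$.
We replace $R$ by a sufficiently large finite extension of $R_1$, and $\cW$ by the normalization of its base change.
We may then assume that $X_K$ is stably rational. Note that $\Omega$ and $Y$ are unchanged.

\smallskip
\emph{Step 3. The volume of $X$.}
We claim that
\begin{equation}\label{eq:volume-X}
\vol(\kappa(X_K))=[\Omega]+[Y\times\Omega]-[Y\times_{\CP^1}\Omega].
\end{equation}
Let $\cS\subset(\CP^1_R)^3$ be defined by the homogenization $h_1h_2=tg$ of the equation $(u-x)f(x,y)=t$.
Here $g$ vanishes exactly where $u$, $x$ or $y$ is infinite.
The special fibre is the union of $\{u=x\}\simeq\CP^1\times\CP^1$ and $\CP^1\times Y$, which meet transversally along a copy of $Y$.
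Let $\Sigma$ be the finite set of zeros of $g$ on this curve. It lies over $\cU$.

Let $\cQ=\{z_1z_2=tz_0^2\}\subset\CP^2_R$.
Near a point of $\cS_\F\setminus\Sigma$, the scheme $\cS$ is either smooth over $R$, or smooth over $\cQ$ via $(h_1,h_2/g)$.
So $\cS$ is normal by Serre's criterion. It is connected, hence a model of $\kappa(\A^2_K)$.
By Lemma \ref{lem:tau}, $\tau_\cS=1$ on $\cS_\F\setminus\Sigma$.
Since $[\cS_\F]=1+[Y]-[Y]=1$, Lemma \ref{lem:fubini} and (\ref{eq:vol}) give
\begin{equation}\label{eq:correction}
\sum_{s\in\Sigma}(\tau_\cS(s)-1)=0.
\end{equation}

Let $\cX=\cS\times_{\CP^1_R}\cW$, where $\cS$ maps to $\CP^1_R$ via $u$.
Over $\cU$, the projection $\cX\to\cS$ is smooth.
Over a bad point $u_0$, the fibre of $\cS$ is the transversal union of $Y$ and the line $x=u_0$.
So near the bad fibres, $\cX$ is locally smooth over $\cW$ or \'etale over $\cQ\times_R\cW$.
It follows that $\cX$ is a model of $\kappa(X_K)$.

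By Lemma \ref{lem:tau}, $\tau_\cX$ is the pullback of $\tau_\cW$ at all points of $\cX_\F$ which do not lie over $\Sigma$.
Over $s\in\Sigma$ it is the pullback of $\tau_\cS(s)$, while $\tau_\cW=1$ there.
The fibres of $\cX$ over the points of $\Sigma$ are all isomorphic to the same toric variety $P_0$.
By Lemma \ref{lem:fubini},
$$
\vol(\kappa(X_K))=[\cS_\F\times_{\CP^1}\Omega]+\sum_{s\in\Sigma}(\tau_\cS(s)-1)\cdot[P_0].
$$
The sum vanishes by (\ref{eq:correction}). Inclusion--exclusion on $\cS_\F$ now gives (\ref{eq:volume-X}).

\smallskip
\emph{Step 4. Conclusion.}
The branch locus of $Y\to\CP^1_\F$ is disjoint from that of the cover in Step 1.
As $\CP^1_\F$ is simply connected, the latter cover still has Galois group $S_\ell$ over $\F(Y)$.
Let $T$ be its norm one torus over $\F(Y)$.

The variety $Y\times_{\CP^1}\bar P$ is smooth away from the bad fibres, and \'etale over $\bar P$ near them.
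It is thus a model of $\kappa(T)$ on which $\tau$ is the pullback of $\tau_{\bar P}$.
So $Y\times_{\CP^1}\Omega'$ has the same class as a nodal model of $\kappa(T)$.
Over $\cU_\F$, both $\Omega$ and $\Omega'$ map to $\mathcal P_\F$ with fibres of class $1$.
Hence
$$
[Y\times_{\CP^1}\Omega]=[Y\times_{\CP^1}\Omega']+e\beta.
$$
The left hand side of (\ref{eq:volume-X}) is $1$ by (\ref{eq:vol}).
Applying the homomorphism of Proposition \ref{prop:measure}, we obtain
$$
\langle\kappa(T)\rangle=\mu(Y\times\Omega)+\mu([\Omega]-e\beta-1)\ \ \text{in}\ \ \Z[\mathcal E].
$$
The models $Y\times V_j$ are nodal, so the right hand side is an integral combination of the classes $\langle Y\times V_j\rangle$ and $\langle V_j\rangle$.
By Lemma \ref{lem:torus} and the choice of $a$, none of them is $\langle\kappa(T)\rangle$.
This contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
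The sixfold is the variety $X$ above for $\ell=5$, $t=p$, $\varphi=\theta^2(\theta^3+1)+1$, $e=2$, $A=x^2+1$ and $B=x^2+2$. In particular, it is retract rational over $\Q$.
The branch points of $1/\varphi$ over $\Q$ are $0$, $1$ and a point of degree three.
So for almost all $p$, the conditions of Steps 1 and 2 hold, except possibly the one on the size of $a$.

To dispense with this condition, we extend $\mathcal P$ to a smooth projective variety over $\Q$ with a morphism to $\CP^1$, and spread out.
For almost all $p$ we may then take $\cW$ smooth over $R$.
Let $W=\cW_\F$.
By Lemmas \ref{lem:tau} and \ref{lem:fubini}, we may replace $\Omega$ by $W$ in (\ref{eq:volume-X}).
The three resulting varieties are smooth and projective.
If $X_\C$ were stably rational, we would get
$$
\langle\F\rangle=\langle W\rangle+\langle Y\times W\rangle-\langle\kappa(T)\rangle.
$$
The variety $W$ is fibred over $\CP^1$ with geometrically rational generic fibre, so $\kappa(W)$ has no base.
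As $Y$ has genus one, Lemma \ref{lem:torus} shows that the last term cannot cancel. This is a contradiction.
\end{proof}

\begin{remark}
Our obstruction needs a nontrivial valuation on the ground field, and we do not know whether retract and stable rationality agree over $\overline\F_p$.
In positive characteristic, we do not claim that the examples have smooth projective models.
Finally, Fiammengo and L\"uders \cite{FL} have shown that a rationally connected complex variety with a decomposition of the diagonal need not be $\A^1$-connected.
The remaining question of Asok and Morel \cite[Remark 2.3.11]{asok-morel}, whether $\A^1$-connected smooth proper varieties are retract rational, is not answered by our method.
\end{remark}

\end{document}
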